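\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem*{definition}{Definition}

\newcommand{\vep}{\varepsilon}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\cyc}{\mathfrak{c}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Cor}{\operatorname{Cor}}

\begin{document}
\title[Density of mixing for flows with nondegenerate saddles]
{Density of mixing for area-preserving flows with nondegenerate
saddles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every closed oriented surface of genus $g\geq 2$, mixing flows
are $C^\infty$-dense among the smooth area-preserving flows which
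have only nondegenerate saddles and no saddle connections. In
particular, such mixing flows exist in genus two. The proof
repeatedly uses saddle loops to turn most of the flow into a special
flow over a circle rotation, each time on a different subsurface.
\end{abstract}
\maketitle

\section{Closed 1-forms and area-preserving flows}
Let $M$ be a closed connected oriented surface of genus $g\geq 2$.
Fix a smooth area form $\omega$ of total area one and let $\mu$ be
the corresponding measure. A smooth closed 1-form $\eta$ defines a
vector field $X$ by $\omega(X,\cdot\,)=\eta$, and hence a
$\mu$-preserving flow $(\Phi^\eta_t)_{t\in\R}$. Every smooth
$\mu$-preserving flow arises in this way. We give the space of closed
forms the $C^\infty$ topology.

A zero $p$ of $\eta$ is a (nondegenerate) \emph{saddle} if a local
primitive of $\eta$ has a nondegenerate indefinite Hessian at $p$.
The linear part of $X$ at $p$ then has eigenvalues $\pm1/C_p$, where
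$C_p>0$ will be called the \emph{constant} of the saddle. Let
$\mathcal S$ be the open set of closed forms all of whose zeros are
saddles. Such a form has $2g-2$ zeros. A \emph{saddle connection} is
a regular orbit which tends to a saddle in both time directions, and
it is a \emph{loop} if the two saddles coincide. Let
$\mathcal N\subset\mathcal S$ consist of the forms without saddle
connections. By Maier's decomposition theorem (see \cite{NZ}), if
$\eta\in\mathcal N$ then every regular orbit of $\Phi^\eta$ is dense.

The flow is \emph{mixing} if
$\int\varphi\circ\Phi^\eta_t\cdot\psi\,d\mu\to
\int\varphi\,d\mu\int\psi\,d\mu$ as $t\to\infty$ for all
$\varphi,\psi\in L^2(\mu)$. Kochergin \cite{Ko75} obtained mixing
flows on surfaces by using degenerate saddles. A nondegenerate saddle
produces only a logarithmic singularity of the return time. Such
singularities can still cause mixing if they are asymmetric, as
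happens when some loop bounds a disc. This was conjectured by Arnold
\cite{Ar} and proved by Sinai and Khanin \cite{SK}; see also
\cite{Ko03,Ra}. In that situation the flow is mixing only on a proper
part of the surface.

For $\eta\in\mathcal N$ the singularities are symmetric. Ulcigrai
proved that the flow of almost every such form is weakly mixing
\cite{Ul09} and not mixing \cite{Ul11}. Absence of mixing in genus
two had been studied by Scheglov \cite{Sc}. Mildly mixing examples
are given in \cite{KK}, and recent work on weak mixing can be found in
\cite{KOZ}. The question of Katok, Sinai and Stepin \cite{KSS},
whether a smooth surface flow with only nondegenerate fixed points can
be mixing, was answered by Chaika and Wright \cite{CW} with an example
in genus five. This leaves the problem of deciding which surfaces
carry such flows, and which flows can be approximated by them. To our
knowledge, no example was known in genus two, three or four, and no
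density result was known in any genus.

We show that \emph{for every $g\geq2$ the forms with mixing flows are
dense in $\mathcal N$} (see Theorem~\ref{main}). Thus the exceptional
set in \cite{Ul11} is dense in every genus. Moreover, the constants of
the saddles can be prescribed, subject to the following condition
(see Corollary~\ref{exist}).

\begin{definition}
The constants $(C_p)$, and the form $\eta$, are \emph{nonresonant} if
$\sum_p\sigma_pC_p\neq0$ for every nonzero vector $(\sigma_p)$ with
entries in $\{-1,0,1\}$. For $g=2$ this means that the two constants
are different.
\end{definition}

Our starting point is the method by which Fr\k{a}czek \cite{Fr}
proved that mild mixing is dense among translation flows. He perturbs
a flow until it has so many saddle connections that it becomes a
special flow over a circle rotation, and then applies a result about
such special flows. In our setting one reduction of this kind gives no
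asymmetry if the special flow fills the whole surface. We therefore
perform it infinitely many times, on subsurfaces of genus one whose
areas tend to one. Each subsurface is bounded by loops, and these
loops make its roof function asymmetric.

The argument has three ingredients. In Section~\ref{secper} we
approximate a given form by a completely periodic one and encode the
latter by a directed graph. In Section~\ref{sectwist} we attach to
each cycle of the graph a small perturbation which replaces the
identity return map by a rotation of order $q$ and does not change the
roof function. In Section~\ref{secspec} we prove a decay of
correlations for these special flows which is uniform in large $q$
and holds for all large times. In Section~\ref{secmix} we let the
cycle travel through the graph and pass to the limit.

Several further ideas are borrowed. That orbits confined for a long
time to a part of the surface may see symmetric singularities
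asymmetrically is the idea behind \cite{CW}. The shearing is that of
\cite{Ar,SK}, and we exploit it by an integration by parts in the
spirit of \cite{FU}. The graph and its connectivity condition come
from the theory of harmonic forms \cite{Ca,FKL}. The passage to the
limit follows the pattern of the Anosov--Katok method \cite{AK}, with
overlapping time intervals of mixing as in \cite{Fa}.

\section{Periodic forms and their graphs}\label{secper}

\subsection{Cylinders and loops}
Call $\eta\in\mathcal S$ \emph{periodic} if every separatrix is a
loop and all other regular orbits are closed. Each saddle, together
with its two loops, then forms a figure eight. The complement of the
figure eights is a finite union of open \emph{cylinders} filled with
closed orbits. On a cylinder $\eta$ has a primitive $H$, whose level
sets are the orbits. The length of the range of $H$ is the
\emph{width} of the cylinder. The cylinder is called \emph{convex} if
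the period of the orbit, as a function of $H$, has positive second
derivative. For a continuous function $\varphi$ on $M$ we write
$\overline\varphi(z)$ for the time average of $\varphi$ along the
closed orbit of $z$.

Let $\Gamma(\eta)$ be the connected graph whose vertices are the
saddles and whose edges are the cylinders, directed so that $H$
increases. A small invariant neighbourhood of a figure eight is a pair
of pants, so three ends of cylinders meet there. One end runs along
both loops and fills two opposite quadrants at the saddle. Each of the
other two ends runs along one loop and fills one of the remaining
quadrants. For a loop $\ell$, we denote by $e(\ell)$ the edge whose
end runs along $\ell$ alone.

The sign of a local primitive vanishing at the saddle alternates from
quadrant to quadrant. Hence at each vertex either one edge enters and
two leave, or two enter and one leaves. In both cases the solitary
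edge is the one which runs along both loops.

By a \emph{cycle} we mean a directed closed path without repeated
vertices. The graph is \emph{strongly connected} if every vertex can
be reached from every other by a directed path.

\begin{lemma}\label{graph}
Suppose that $\Gamma(\eta)$ is strongly connected. If an edge $e$ ends
at the vertex where an edge $e'$ begins, then some cycle contains both
$e$ and $e'$.
\end{lemma}

\begin{proof}
By strong connectivity, every edge lies on a cycle. If $e$ is the only
edge entering the common vertex, take a cycle through $e'$. Otherwise
$e'$ is the only edge leaving it, and we take a cycle through $e$.
\end{proof}

\subsection{Approximation by periodic forms}
\begin{definition}
A periodic form is \emph{admissible} if it is nonresonant, its graph
is strongly connected, and the widths of its cylinders are linearly
independent over $\Q$.
\end{definition}

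\begin{lemma}\label{approx}
Every neighbourhood of a form $\eta\in\mathcal N$ contains an
admissible form. If $\eta$ is nonresonant, this form can be chosen
equal to $\eta$ near the saddles.
\end{lemma}

\begin{proof}
We make four arbitrarily small perturbations. For each saddle $p$, let
$H_p$ be the local primitive of $\eta$ vanishing at $p$, and let
$\chi_p$ be a bump function supported near $p$ and equal to $1$ in a
smaller neighbourhood of $p$.

Adding $\vep_p\,d(\chi_pH_p)$ divides $C_p$ by $1+\vep_p$, so we can
make the form nonresonant. We omit this step if $\eta$ is already
nonresonant.

Every class in $H^1(M,\R)$ is represented by a form vanishing near the
saddles. Adding a small form of this type, we make all periods
rational. The form is now the differential of a circle-valued Morse
function.

Adding small multiples of the forms $d\chi_p$, we make the critical
values of this function distinct. Each component of a level set is
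then a circle or a figure eight, so the form is periodic.

Finally, on each cylinder we add a small form $\rho(H)\,dH$, where
$\rho$ has compact support in the range of $H$. This keeps the orbits
and changes the width by $\int\rho$. So we can make the widths
independent over $\Q$.

It remains to show that every periodic form close enough to $\eta$ has
a strongly connected graph. As $\Phi^\eta$ has a dense orbit, it has a
closed transversal $\gamma_0$. This curve is transverse to all nearby
flows too. We claim that it meets all their closed orbits.

Suppose not. Then there are forms $\eta_n\to\eta$ in $\mathcal S$ with
closed orbits which avoid $\gamma_0$ and converge in the Hausdorff
metric to a set $Y$. This set is compact, connected and
$\Phi^\eta$-invariant. By transversality it is disjoint from
$\gamma_0$. It is not a single saddle, since a closed orbit of
$\eta_n$ in a small disc would surround an extremum of a local
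primitive. Thus $Y$ contains a regular orbit of $\Phi^\eta$. Such an
orbit is dense, which is a contradiction.

If the graph of a nearby periodic form were not strongly connected,
there would be a nonempty proper set $U$ of vertices such that all
edges between $U$ and its complement point towards $U$. Choose one
closed orbit in each of these cylinders. Oriented by the flow, they
form, up to a common sign, the boundary of a subsurface. Hence their
total intersection number with $\gamma_0$ is zero. But each of them
crosses $\gamma_0$, and all crossings have the same sign.
\end{proof}

\section{Twisting along a cycle}\label{sectwist}
In this section $\eta$ is an admissible form and $\cyc$ is a cycle of
$\Gamma(\eta)$. Its vertices are $p_1,\ldots,p_r$ and its edges are
$e_1,\ldots,e_r$, where $e_i$ leads from $p_i$ to $p_{i+1}$ and
indices are taken mod $r$. Let $W_i$ be the width of $e_i$, let
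$W=W_1+\ldots+W_r$, and let $M_\cyc$ be the union of these cylinders.

\subsection{A special representation}
At $p_i$, one of the edges $e_{i-1},e_i$ runs along both loops and the
other runs along a single loop $\ell_i$. The two cylinders lie on the
two sides of $\ell_i$. Choose a short transversal arc across each
$\ell_i$, and join consecutive arcs by transversal arcs inside the
cylinders. We obtain a smooth simple closed transversal $\gamma$. It
meets each orbit in $M_\cyc$ and each $\ell_i$ exactly once, and it
meets no other orbit. Parametrize $\gamma$ by $x\in\R/W\Z$ so that
$\eta=dx$ on $\gamma$, and let $x_i$ be the parameter of
$\gamma\cap\ell_i$. Then $x_{i+1}-x_i=W_i$.

For $x\notin\{x_1,\ldots,x_r\}$ let $f(x)$ be the period of the orbit
of $\gamma(x)$. The function $f$ is smooth, integrable and bounded
away from zero. The map $\Psi(x,s)=\Phi^\eta_s(\gamma(x))$ identifies
\[
X^f=\{(x,s):0\leq s<f(x)\}
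\]
with $M_\cyc$ and carries $dx\,ds$ to $\mu$. The next lemma is a
version of the classical computation in \cite{Ar}.

\begin{lemma}\label{log}
There are numbers $A_i^\pm$ with
$\{A_i^+,A_i^-\}=\{C_{p_i},2C_{p_i}\}$ such that
\begin{equation}\label{asym}
hf'(x_i\pm h)\to\mp A_i^\pm,\qquad h^2f''(x_i\pm h)\to A_i^\pm
\qquad\text{as }h\to0^+.
\end{equation}
In particular,
\begin{equation}\label{kappa}
\kappa:=\sum_{i=1}^r(A_i^--A_i^+)\neq0.
\end{equation}
\end{lemma}

\begin{proof}
In Morse coordinates at a saddle $p$ we have $\eta=d(uv)$ and
$\omega=V\,du\wedge dv$ with $V>0$. Then
$X=V^{-1}(u\partial_u-v\partial_v)$ and $C_p=V(0,0)$. The orbit $uv=h$
crosses a small square $(0,b]^2$ in time
\[
\tau(h)=\int_{\sqrt h}^bV(u,h/u)\,\frac{du}{u}
+\int_{\sqrt h}^bV(h/v,v)\,\frac{dv}{v}.
\]
Differentiating, we get $\tau'(h)=-C_p/h+O(h^{-1/2})$ and
$\tau''(h)=C_p/h^2+O(h^{-3/2})$. The other quadrants are treated in
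the same way, and the time spent away from the saddle is smooth up to
$h=0$. Closed orbits on one side of $\ell_i$ pass near $p_i$ once, and
those on the other side pass near it twice. This gives (\ref{asym}).
Finally $\kappa=\sum_i\pm C_{p_i}$, which is nonzero by nonresonance.
\end{proof}

\subsection{The twisted forms}
Fix $0<a<\inf f$. On the annulus
$\mathcal A=\{\Phi^\eta_y(\gamma(x)):-a\leq y\leq0\}$ use the
coordinates $(x,y)$. In them $\eta=dx$ and $\omega=dy\wedge dx$. Fix a
smooth function $\rho$ with compact support in $(-a,0)$ and integral
one. For an integer $q\geq1$ put
\[
\eta^q=\eta-\frac Wq\,\rho(y)\,dy\ \text{ on }\mathcal A,\qquad
\eta^q=\eta\ \text{ elsewhere}.
\]
This form is closed, it has the same zeros as $\eta$, and it equals
$\eta$ near them. Clearly $\eta^q\to\eta$ as $q\to\infty$.

On $\mathcal A$ the new vector field is
$\partial_y+(W/q)\rho(y)\partial_x$. So an orbit still crosses
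$\mathcal A$ in time $a$, but its coordinate $x$ increases by $W/q$.
It follows that
\[
\Psi_q(x,s)=\Phi^{\eta^q}_s(\gamma(x))
\]
is a measure-theoretic isomorphism between the special flow over the
rotation $x\mapsto x+W/q$ under \emph{the same roof $f$} and the
restriction of $\Phi^{\eta^q}$ to $M_\cyc$. The flow on the other
cylinders is unchanged. The maps $\Psi_q$ preserve measure and
converge pointwise to $\Psi$. Approximating by continuous functions,
we get
\begin{equation}\label{charts}
F\circ\Psi_q\to F\circ\Psi\ \text{ in }L^2(X^f)
\quad\text{for every }F\in L^2(M_\cyc).
\end{equation}
We write $S_nf(x)=\sum_{l=0}^{n-1}f(x+lW/q)$ for $n\geq0$ and
$S_nf(x)=-\sum_{l=n}^{-1}f(x+lW/q)$ for $n<0$. Lengths of orbits are
measured in a fixed Riemannian metric on $M$.

\begin{lemma}\label{twist}
Let $e$ be an edge of $\cyc$, let $\vep>0$, and let $\mathcal F$ be a
finite set of continuous functions on $M$. There are arbitrarily large
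$q$ with the following properties.
\begin{enumerate}
\item[(i)] The form $\eta^q$ is admissible and its graph is identified
with $\Gamma(\eta)$. The cylinders outside $\cyc$ are unchanged, and
the new cylinders of $\cyc$ fill $M_\cyc$ up to a null set.
\item[(ii)] The new cylinder $Z$ corresponding to $e$ is convex, and
$\mu(M_\cyc\setminus Z)<\vep$.
\item[(iii)] For $\varphi\in\mathcal F$, the averages along the orbits
of $\eta^q$ satisfy
\[
\int_{M_\cyc}\Big|\overline\varphi-
\frac1{\mu(M_\cyc)}\int_{M_\cyc}\varphi\,d\mu\Big|\,d\mu<\vep.
\]
\item[(iv)] The loops $\ell$ of $\eta^q$ with $e(\ell)$ in $\cyc$ are
longer than $1/\vep$. The other loops are unchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $e=e_r$. Fix $0<\delta<1/r$. The numbers
$1,W_1/W,\ldots,W_{r-1}/W$ are independent over $\Q$. By Kronecker's
theorem, there are arbitrarily large $q$ for which the fractional
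parts $\{qW_i/W\}$, $i<r$, all lie in $(0,\delta)$. For such $q$ the
points $x_1,\ldots,x_r$ are distinct modulo $W/q$ and keep their
cyclic order. They divide the circle $\R/(W/q)\Z$ into arcs of lengths
\[
W_i'=\frac Wq\{qW_i/W\}\quad(i<r),\qquad
W_r'=\frac Wq-\sum_{i<r}W_i'.
\]

The separatrix which leaves $p_i$ along $\ell_i$ now meets $\gamma$ at
the points $x_i+lW/q$, $l=1,\ldots,q$, and then returns to $p_i$. So
it is again a loop, and it crosses $\mathcal A$ exactly $q$ times. All
other loops avoid $\mathcal A$. This gives (iv) for large $q$. The
remaining orbits through $\gamma$ are closed. They form $r$ cylinders,
the $i$-th of which leads from $p_i$ to $p_{i+1}$ and has width
$W_i'$. Thus $\eta^q$ is periodic and has the same graph as $\eta$.
The $\Q$-span of $W_1',\ldots,W_r'$ contains $W$, and hence all the
$W_i$. So it equals the span of $W_1,\ldots,W_r$, and the widths of
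all cylinders remain independent. This proves (i).

The set $M_\cyc\setminus Z$ corresponds to the part of $X^f$ over a
set of measure at most $r\delta W$. Since $f$ is integrable, its area
is less than $\vep$ if $\delta$ is small. The period function of $Z$
is $S_qf$. By (\ref{asym}), there are $c_0,c_1>0$ such that
\[
f''(x)\geq c_0\operatorname{dist}(x,\{x_1,\ldots,x_r\})^{-2}-c_1 .
\]
Every orbit of the rotation comes within $W/q$ of $x_1$. Therefore
$S_qf''\geq c_0q^2/W^2-c_1q$, which is positive for large $q$. This
proves (ii).

For (iii), we may assume that $\int_{M_\cyc}\varphi\,d\mu=0$.
Averaging along orbits is a contraction in $L^1$. So, by
(\ref{charts}), it is enough to consider the averages of the fixed
function $\varphi\circ\Psi$ along the orbits of the special flow. Put
$\varphi_*(x)=\int_0^{f(x)}\varphi(\Psi(x,s))\,ds$. The average along
the orbit of $(x,s)$ is $S_q\varphi_*(x)/S_qf(x)$. This function is
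invariant under the rotation, so its norm in $L^1(X^f)$ equals
\[
\int\frac{|S_q\varphi_*|}{S_qf}\,f\,dx
=\int\frac{|S_q\varphi_*|}{S_qf}\,\frac{S_qf}{q}\,dx
=\int\frac{|S_q\varphi_*|}{q}\,dx.
\]
The Riemann sums of an integrable function converge in $L^1$ to its
mean, as one sees by approximating it by continuous functions. Since
$\varphi_*$ has mean zero, the last integral tends to zero as
$q\to\infty$.
\end{proof}

\section{Special flows over rational rotations}\label{secspec}
Rescaling $x$ does not affect (\ref{asym}), so in the next proposition
we take $W=1$. Let $f$ be smooth on
$(\R/\Z)\setminus\{x_1,\ldots,x_r\}$ and bounded away from zero, and
assume (\ref{asym}) and (\ref{kappa}). Let $(T^q_t)_{t\in\R}$ be the
special flow on $X^f$ over the rotation by $1/q$. It is essential that
no relation between $t$ and $q$ is imposed below.

\begin{proposition}\label{key}
Let $J$ be a component of $(\R/\Z)\setminus\{x_1,\ldots,x_r\}$ on
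which $f''>0$. Let $F,G\in L^2(X^f)$ be real functions which vanish
for $x\notin J$, and assume that $\int_0^{f(x)}F(x,s)\,ds=0$ for
almost every $x$. Then
\[
\int_{X^f}F\circ T^q_t\cdot G\,dx\,ds\to0
\quad\text{as }\min(t,q)\to\infty.
\]
\end{proposition}

\begin{proof}
The proof has three steps. First we integrate by parts. Then we treat
the orbits which have gone round the circle, using $\kappa\neq0$.
Finally we treat those which have stayed over $J$, using convexity.

{\bf Step 1.} The integral is at most $\|F\|_2\|G\|_2$ in absolute
value, so it is enough to consider dense sets of functions. Lift $J$
to an interval in $\R$. We may assume that $F=\partial_su$, and that
$u$ and $G$ are smooth with compact support in
$\{x\in J,\ 0<s<f(x)\}$. Indeed, the functions $a(x)b'(s/f(x))$ with
$a\in C_c^\infty(J)$ and $b\in C_c^\infty(0,1)$ are such derivatives,
and they span a dense subspace of the allowed functions $F$.

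Extend $u$ and $G$ by zero to $\R^2$. Choose a compact interval
$K\subset J$ such that both supports lie over the interior of $K$.
Below, $C$ and the constants in $O(\cdot)$ depend only on $f,u,G,K$. A
subscript $\delta$ indicates an additional dependence on $\delta$.

For integers $n,j\geq0$ put
\[
P_{n,j}(x,s)=\big(x+n/q-j,\ s+t-S_nf(x)\big),\qquad
E_{n,j}=\supp G\cap P_{n,j}^{-1}(\supp u).
\]
On $E_{n,j}$ the map $P_{n,j}$ coincides with $T^q_t$. These sets are
pairwise disjoint, and
\[
\int F\circ T_t^q\cdot G
=\sum_{n,j}\int(\partial_su)\circ P_{n,j}\cdot G .
\]
Only points $x\in K_{n,j}:=K\cap(K+j-n/q)$ contribute to the term
$(n,j)$.

Let $\chi=\chi_{n,j}:K_{n,j}\to[0,1]$ be a smooth function such that
$S_nf$ is smooth and $S_nf'\neq0$ on $\supp\chi$. We have
\[
\partial_x(u\circ P_{n,j})=(\partial_xu)\circ P_{n,j}
-S_nf'\cdot(\partial_su)\circ P_{n,j}.
\]
The function $u\circ P_{n,j}\cdot G$ vanishes for $x$ near the ends of
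$K_{n,j}$. Hence an integration by parts in $x$ gives
\[
\int(\partial_su)\circ P_{n,j}\cdot G\chi
=\int(\partial_xu)\circ P_{n,j}\cdot\frac{G\chi}{S_nf'}
+\int u\circ P_{n,j}\cdot
\partial_x\Big(\frac{G\chi}{S_nf'}\Big).
\]
Both integrands on the right vanish outside $E_{n,j}$. Summing over
the pairs $(n,j)$ with $E_{n,j}\neq\emptyset$, we obtain
\begin{equation}\label{parts}
\Big|\int F\circ T^q_t\cdot G\Big|\leq C\sup_{n,j}Q_{n,j}+C|B|.
\end{equation}
Here
\[
Q_{n,j}=\sup_{\supp\chi_{n,j}}
\Big(\frac{1+|\chi_{n,j}'|}{|S_nf'|}
+\frac{|S_nf''|}{|S_nf'|^2}\Big),
\]
and $|B|$ is the Lebesgue measure of the set $B$ of those $x$ for
which there are $s,n,j$ with $(x,s)\in E_{n,j}$ and
$\chi_{n,j}(x)\neq1$.

To define the cut-off functions, fix $0<\delta<1/4$ and a smooth
function $\theta:\R\to[0,1]$ which vanishes on $[-1,1]$ and equals $1$
outside $(-2,2)$.

{\bf Step 2.} For $j\geq1$ let
\[
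\chi_{n,j}(x)=\prod_{i=1}^r
\theta\big(\delta^{-1}\sin\pi q(x-x_i)\big).
\]
This function does not depend on $(n,j)$, and it differs from $1$ on a
subset of $K$ of measure at most $2r\delta$. Its derivative is
$O_\delta(q)$.

Let $x\in\supp\chi_{n,j}$ and let $h_0>0$ be small. Consider the
points $x+l/q$, $0\leq l<q$, which lie within $h_0$ of $x_i$ on a
given side. Their distances from $x_i$ are $(m+\vartheta)/q$,
$m=0,1,\ldots$, where $\delta/\pi\leq\vartheta\leq1$. The reciprocals
of these distances add up to $q\log q+O_{\delta,h_0}(q)$, and the
squares of the reciprocals add up to $O_\delta(q^2)$. The points at
distance at least $h_0$ from all the $x_i$ contribute $O_{h_0}(q)$ to
$S_qf'$ and to $S_qf''$. Since $h_0$ is arbitrary, (\ref{asym}) shows
that, uniformly on $\supp\chi_{n,j}$,
\[
\frac{S_qf'}{q\log q}\to\kappa\ \text{ as }q\to\infty,
\qquad S_qf''=O_\delta(q^2).
\]

The rotation has period $q$, so $S_nf=jS_qf+S_{n-jq}f$. For
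$x\in K_{n,j}$, the last sum has fewer than $q$ terms, all evaluated
at points of $K$. Its first two derivatives are therefore $O(q)$.
Hence, for all $q$ larger than a bound independent of $n$, $j$ and
$t$,
\[
|S_nf'|\geq\tfrac12|\kappa|\,jq\log q,\qquad
S_nf''=O_\delta(jq^2)\qquad\text{on }\supp\chi_{n,j}.
\]
Thus $Q_{n,j}=O_\delta(1/\log q)$ for all $j\geq1$.

{\bf Step 3.} Let $j=0$. If $x\in K_{n,0}$, then the whole segment
from $x$ to $y=x+n/q$ lies in $K$. If moreover $(x,s)\in E_{n,0}$,
then
\begin{equation}\label{time}
S_nf(x)=t+O(1).
\end{equation}
So, for large $t$, only indices $n\geq t/C$ occur. For them put
\[
\chi_{n,0}=\theta\Big(\frac{S_nf'}{\delta n}\Big).
\]
On $K_{n,0}$ we have $S_nf''=O(n)$, and so $\chi_{n,0}'=O_\delta(1)$.
On the support of $\chi_{n,0}$ we have $|S_nf'|\geq\delta n$. Hence
$Q_{n,0}=O_\delta(1/t)$.

Let $B_0$ be the part of $B$ which comes from $j=0$. Take $x\in B_0$,
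with a corresponding index $n$ and endpoint $y$. Then (\ref{time})
holds and $|S_nf'(x)|\leq2\delta n$. Comparing the sums with
integrals, we get
\begin{equation}\label{two}
\int_x^yf=\frac tq+O(1/q),\qquad
\Big|\int_0^1f'\big((1-\sigma)x+\sigma y\big)\,d\sigma\Big|
\leq2\delta+O(1/q).
\end{equation}
Let $\tilde x>x$ be another point of $B_0$, with endpoint $\tilde y$.
By the first relation in (\ref{two}),
\[
\int_y^{\tilde y}f=\int_x^{\tilde x}f+O(1/q).
\]
Since $f$ is bounded away from zero, $\tilde y\geq y-C/q$. On $K$ we
have $0<c_0\leq f''\leq C$. Therefore, for $0\leq\sigma\leq1$,
\[
f'\big((1-\sigma)\tilde x+\sigma\tilde y\big)
-f'\big((1-\sigma)x+\sigma y\big)
\geq c_0(1-\sigma)(\tilde x-x)-C/q.
\]
Integrating over $\sigma$ and using the second relation in
(\ref{two}), we find that $\tilde x-x\leq C(\delta+1/q)$. So $B_0$ has
diameter at most $C(\delta+1/q)$.

Altogether, for large $t$ and $q$ the right-hand side of (\ref{parts})
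is at most
\[
O_\delta(1/\log q)+O_\delta(1/t)+C(\delta+1/q).
\]
Since $\delta$ is arbitrary, the proposition follows.
\end{proof}

\begin{corollary}\label{corr}
Let $\eta$, $\cyc$ and $\eta^q$ be as in Section~\ref{sectwist}, and
let $Z$ be a convex cylinder of $\eta$ which belongs to $\cyc$. If
$\varphi,\psi:M\to[-1,1]$ are continuous, then
\begin{multline*}
\limsup_{\min(t,q)\to\infty}
\Big|\int\varphi\circ\Phi^{\eta^q}_t\cdot\psi\,d\mu
-\int\varphi\,d\mu\int\psi\,d\mu\Big|\\
\leq4\mu(M\setminus Z)
+\int_Z\Big|\overline\varphi-\int\varphi\,d\mu\Big|\,d\mu,
\end{multline*}
where $\overline\varphi$ is the average along the orbits of $\eta$.
\end{corollary}

\begin{proof}
Put $m=\int\varphi\,d\mu$ and
$F=(\varphi-\overline\varphi)\mathbf 1_Z$. Then
\[
\varphi-m=F+(\overline\varphi-m)\mathbf 1_Z
+(\varphi-m)\mathbf 1_{M\setminus Z}.
\]
The last two terms contribute at most
$\int_Z|\overline\varphi-m|\,d\mu+2\mu(M\setminus Z)$ to the
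correlation with $\psi$. The correlation of $F$ with
$\psi\mathbf 1_{M\setminus Z}$ is at most $2\mu(M\setminus Z)$ in
absolute value. With $G=\psi\mathbf 1_Z$, what remains is
\[
\int F\circ\Phi_t^{\eta^q}\cdot G\,d\mu
=\int_{X^f}(F\circ\Psi_q)\circ T^q_t\cdot(G\circ\Psi_q)\,dx\,ds .
\]
By (\ref{charts}), replacing $\Psi_q$ by $\Psi$ changes this integral
by a quantity which tends to zero as $q\to\infty$, uniformly in $t$.
After this replacement it tends to zero by Lemma~\ref{log} and
Proposition~\ref{key}.
\end{proof}

\section{Mixing of area-preserving flows}\label{secmix}

\begin{theorem}\label{main}
Let $g\geq2$. Every $C^\infty$-neighbourhood of a form
$\eta\in\mathcal N$ contains a form $\eta_\infty\in\mathcal N$ whose
flow is mixing. If $\eta$ is nonresonant, then $\eta_\infty$ can be
chosen with the same saddles and the same constants as $\eta$.
\end{theorem}

\begin{proof}
We first fix a route through the graph. We then twist successively
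along the cycles of this route. Finally we check that the errors tend
to zero and pass to the limit.

{\bf Step 1.} Fix a complete metric defining the topology of the space
of smooth closed forms. Let $\mathcal V_0\subset\mathcal S$ be an
arbitrarily small closed neighbourhood of $\eta$. By
Lemma~\ref{approx} and one application of Lemma~\ref{twist}, the
interior of $\mathcal V_0$ contains an admissible form $\eta_1$ with a
convex cylinder $Z_1$. If $\eta$ is nonresonant, we take $\eta_1$
equal to $\eta$ near the saddles.

The graph $\Gamma=\Gamma(\eta_1)$ is strongly connected. So there is
an infinite directed path $E_1,E_2,\ldots$ which starts with the edge
$E_1$ corresponding to $Z_1$ and passes through every edge infinitely
often. By Lemma~\ref{graph}, for each $k$ we can choose a cycle
$\cyc_k$ containing $E_k$ and $E_{k+1}$.

Fix continuous functions $\varphi_i:M\to[-1,1]$, $i\geq1$, which span
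a dense subspace of $L^2(\mu)$. For a closed form $\xi$ put
\[
\Cor_k(\xi,t)=\max_{i,j\leq k}
\Big|\int\varphi_i\circ\Phi^\xi_t\cdot\varphi_j\,d\mu
-\int\varphi_i\,d\mu\int\varphi_j\,d\mu\Big|.
\]
This is a continuous function of $(\xi,t)$.

{\bf Step 2.} Suppose that we have an admissible form $\eta_k$ in the
interior of $\mathcal V_{k-1}$, that its graph is identified with
$\Gamma$, and that its cylinder $Z_k$ corresponding to $E_k$ is
convex. Let $L_k$ be the length of the shortest loop of $\eta_k$, and
put
\[
b_k=\mu(M\setminus Z_k),\qquad
\vep_k=4b_k+\max_{i\leq k}\int_{Z_k}
\Big|\overline{\varphi_i}-\int\varphi_i\,d\mu\Big|\,d\mu+\frac1k,
\]
where the averages are taken along the orbits of $\eta_k$.

Construct the forms $\eta_k^q$ by twisting along $\cyc_k$. By
Corollary~\ref{corr}, there are $t_k>t_{k-1}+1$ (with $t_0=0$) and
$q_k$ such that
\begin{equation}\label{unif}
\Cor_k(\eta_k^q,t)\leq\vep_k
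\quad\text{for all }t\geq t_k\text{ and }q\geq q_k.
\end{equation}
Note that $t_k$ is fixed before $q$ is chosen.

Next choose a closed neighbourhood
$\mathcal V_k\subset\mathcal V_{k-1}$ of $\eta_k$, of diameter less
than $1/k$, such that every $\xi\in\mathcal V_k$ has the following
properties:
\begin{enumerate}
\item[(a)] if $k\geq2$, then $\Cor_{k-1}(\xi,t)\leq\vep_{k-1}+1/k$ for
all $t\in[t_{k-1},t_k]$;
\item[(b)] $\xi$ has no saddle connection shorter than $L_k/2$.
\end{enumerate}
Condition (a) can be met because $\eta_k$ satisfies (\ref{unif}) for
the index $k-1$ and the time interval is compact. As for (b), the
initial arc of length $L_k/2$ of each outgoing separatrix of $\eta_k$
contains no saddle except its starting point. By the unstable manifold
theorem this arc varies $C^1$-continuously with the form, so the same
holds for all nearby forms.

Finally, apply Lemma~\ref{twist} with $e=E_{k+1}$, $\vep=1/k$ and
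$\mathcal F=\{\varphi_1,\ldots,\varphi_{k+1}\}$. Choose the integer
$q\geq q_k$ given there so large that $\eta_k^q$ lies in the interior
of $\mathcal V_k$, and put $\eta_{k+1}=\eta_k^q$. This form satisfies
the inductive assumptions.

{\bf Step 3.} We claim that $\vep_k\to0$ and $L_k\to\infty$. For an
edge $e$ and large $k$, let $j=j(e,k)$ be the largest index less than
$k$ such that $e$ belongs to $\cyc_j$. By the choice of the path,
$j(e,k)\to\infty$ as $k\to\infty$. The cylinder $e$ of $\eta_k$ is the
same as that of $\eta_{j+1}$.

Suppose that $e\neq E_k$. Then $e\neq E_{j+1}$, because otherwise
$j+1<k$ and $e$ belongs to $\cyc_{j+1}$. By Lemma~\ref{twist}(ii), the
cylinder $e$ has area less than $1/j$. There are finitely many edges,
so $b_k\to0$. Similarly, by Lemma~\ref{twist}(iv), every loop $\ell$
of $\eta_k$ is longer than $j(e(\ell),k)$. So $L_k\to\infty$.

The union of the cylinders of $\eta_k$ belonging to $\cyc_k$ contains
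$Z_k$. Hence the mean of $\varphi_i$ over this union differs from
$\int\varphi_i\,d\mu$ by at most $2b_k$. By Lemma~\ref{twist}(iii),
\[
\vep_{k+1}\leq4b_{k+1}+2b_k+\frac1k+\frac1{k+1}\to0 .
\]

{\bf Step 4.} The forms $\eta_k$ converge to the unique point
$\eta_\infty$ of $\bigcap_k\mathcal V_k\subset\mathcal S$. By (b),
this form has no saddle connections, so $\eta_\infty\in\mathcal N$. By
(a),
\[
\Cor_k(\eta_\infty,t)\leq\vep_k+\frac1{k+1}
\quad\text{for }t\in[t_k,t_{k+1}].
\]
These intervals cover a half-line and the bound tends to zero. Thus
the correlations of any two functions $\varphi_i,\varphi_j$ tend to
zero, and the flow of $\eta_\infty$ is mixing.

Each $\eta_k$ agrees with $\eta_1$ near the saddles of $\eta_1$, so
$\eta_\infty$ has the same 1-jets as $\eta_1$ at these points. Since
$\eta_\infty$ has exactly $2g-2$ zeros, it has the same saddles and
the same constants as $\eta_1$. This gives the last assertion.
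\end{proof}

\begin{corollary}\label{exist}
Let $g\geq2$ and let $C_1,\ldots,C_{2g-2}$ be nonresonant positive
numbers. Then $M$ carries a smooth $\mu$-preserving mixing flow
without saddle connections whose fixed points are $2g-2$ nondegenerate
saddles with these constants. In genus two, any two different
constants can occur.
\end{corollary}

\begin{proof}
Choose a complex structure on $M$ with a holomorphic 1-form $\alpha$
whose zeros are simple. For all but countably many $\theta$, the form
$\operatorname{Re}(e^{i\theta}\alpha)$ belongs to $\mathcal N$. The
constant of a saddle is proportional to the value of the area form at
that point. So there is an area form $\omega'$ of total area one for
which the constants are $C_1,\ldots,C_{2g-2}$. By Moser's theorem
\cite{Mo}, some diffeomorphism of $M$ carries $\omega'$ to $\omega$.
Apply Theorem~\ref{main} to the image of
$\operatorname{Re}(e^{i\theta}\alpha)$ under this diffeomorphism.
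\end{proof}

\begin{remark}
Nonresonance was needed only to obtain (\ref{kappa}) for the cycles
$\cyc_k$. In genus two a strongly connected graph has one edge from
the first saddle to the second and two edges back, so
$\kappa=\pm(C_1-C_2)$ for both cycles. Our argument therefore does not
decide whether a flow in genus two can be mixing when its two saddles
have equal constants.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AK} D.V. Anosov, A.B. Katok, \emph{New examples in smooth
ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23
(1970), 1--35.

\bibitem{Ar} V.I. Arnold, \emph{Topological and ergodic properties of
closed 1-forms with incommensurable periods}, Funct. Anal. Appl. 25
(1991), 81--90.

\bibitem{Ca} E. Calabi, \emph{An intrinsic characterization of
harmonic one-forms}, in: Global Analysis (Papers in Honor of
K.~Kodaira), Univ. Tokyo Press, 1969, 101--117.

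\bibitem{CW} J. Chaika, A. Wright, \emph{A smooth mixing flow on a
surface with nondegenerate fixed points}, J. Amer. Math. Soc. 32
(2019), 81--117.

\bibitem{FKL} M. Farber, G. Katz, J. Levine, \emph{Morse theory of
harmonic forms}, Topology 37 (1998), 469--483.

\bibitem{Fa} B. Fayad, \emph{Analytic mixing reparametrizations of
irrational flows}, Ergodic Theory Dynam. Systems 22 (2002), 437--468.

\bibitem{FU} G. Forni, C. Ulcigrai, \emph{Time-changes of horocycle
flows}, J. Mod. Dyn. 6 (2012), 251--273.

\bibitem{Fr} K. Fr\k{a}czek, \emph{Density of mild mixing property for
vertical flows of Abelian differentials}, Proc. Amer. Math. Soc. 137
(2009), 4129--4142.

\bibitem{KK} A. Kanigowski, J. Ku{\l}aga-Przymus, \emph{Ratner's
property and mild mixing for smooth flows on surfaces}, Ergodic Theory
Dynam. Systems 36 (2016), 2512--2537.

\bibitem{KOZ} A. Kanigowski, A. Okunev, R. Zelada, \emph{Weak mixing
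for area preserving flows on surfaces}, arXiv:2602.15719.

\bibitem{KSS} A.B. Katok, Ya.G. Sinai, A.M. Stepin, \emph{Theory of
dynamical systems and general transformation groups with invariant
measure}, J. Soviet Math. 7 (1977), 974--1065.

\bibitem{Ko75} A.V. Kochergin, \emph{On mixing in special flows over a
shifting of segments and in smooth flows on surfaces}, Math. USSR-Sb.
25 (1975), 441--469.

\bibitem{Ko03} A.V. Kochergin, \emph{Non-degenerate fixed points and
mixing in flows on a 2-torus}, Sb. Math. 194 (2003), 1195--1224.

\bibitem{Mo} J. Moser, \emph{On the volume elements on a manifold},
Trans. Amer. Math. Soc. 120 (1965), 286--294.

\bibitem{NZ} I. Nikolaev, E. Zhuzhoma, \emph{Flows on 2-dimensional
manifolds}, Lecture Notes in Math. 1705, Springer, 1999.

\bibitem{Ra} D. Ravotti, \emph{Quantitative mixing for locally
Hamiltonian flows with saddle loops on compact surfaces}, Ann. Henri
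Poincar\'e 18 (2017), 3815--3861.

\bibitem{Sc} D. Scheglov, \emph{Absence of mixing for smooth flows on
genus two surfaces}, J. Mod. Dyn. 3 (2009), 13--34.

\bibitem{SK} Ya.G. Sinai, K.M. Khanin, \emph{Mixing for some classes
of special flows over rotations of the circle}, Funct. Anal. Appl. 26
(1992), 155--169.

\bibitem{Ul09} C. Ulcigrai, \emph{Weak mixing for logarithmic flows
over interval exchange transformations}, J. Mod. Dyn. 3 (2009),
35--49.

\bibitem{Ul11} C. Ulcigrai, \emph{Absence of mixing in area-preserving
flows on surfaces}, Ann. of Math. (2) 173 (2011), 1743--1778.
\end{thebibliography}
\end{document}
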